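\documentclass[letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Msg}{\mathrm{Msg}}

\begin{document}

\title{The Cell Probe Cost of Derandomizing Dynamic Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a small probability of error can reduce the time per operation of a dynamic problem from $\Omega((\lg n/\lg\lg n)^2)$ to $O(1)$. The problem is to maintain an $n\times n$ matrix $A$ and two vectors $x,y$ over a prime field under updates of single entries, and to decide whether $Ax=y$. Freivalds' fingerprint does this in constant worst case time with one-sided error. We prove that every deterministic or Las Vegas data structure needs $\Omega(w\lg n/\lg^2 w)$ amortized time in the cell probe model, when cells have $w$ bits and field elements have $\Theta(w)$ bits. For $w=\Theta(\lg n)$, this matches the bound of Larsen [STOC'12], still the highest published for any explicit dynamic problem. To our knowledge, no super-logarithmic gap between randomized and deterministic dynamic data structures was known for this cell size. When $w$ is a small power of $n$, our gap is polynomial.

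The proof brings an analogue of the rank method to dynamic lower bounds. We write the behaviour of a fast data structure as a sum of \emph{few} simple terms with values in $\{-1,0,1\}$, up to an exponentially small error. Counting the terms, rather than measuring their correlation with the answer, is what tells an exact algorithm from a fingerprint.
\end{abstract}

\section{Introduction}
Many of the fastest dynamic data structures are randomized, and much work has gone into replacing them by deterministic ones. Little is known about when this must cost something. The natural setting for the question is Yao's cell probe model~\cite{yao}, since a lower bound there also holds on the word RAM. For cells of $\Theta(\lg n)$ bits, the highest published lower bound for an explicit dynamic problem is $\Omega((\lg n/\lg\lg n)^2)$, first proved by Larsen~\cite{larsen}. A larger gap between randomized and deterministic time would therefore require a new record lower bound.

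In this paper we prove a gap of that full size, for the problem of \emph{dynamic matrix-vector verification}. Here a data structure maintains $A\in\F_p^{n\times n}$ and $x,y\in\F_p^n$, all initially zero. An update assigns a value to one entry of $A$, $x$ or $y$. A query asks whether $Ax=y$.

Freivalds' test~\cite{freivalds} gives a constant time solution. Pick a uniform $r\in\F_p^n$, drawing each entry when it is first needed. Along with $A,x,y$, store the vector $u=r^{\top}A$ and the scalar $\sigma=ux-r^{\top}y$. When $A_{ij}$ grows by $\Delta$, add $r_i\Delta$ to $u_j$ and $r_i\Delta x_j$ to $\sigma$. When $x_j$ or $y_i$ grows by $\Delta$, add $u_j\Delta$ or $-r_i\Delta$ to $\sigma$. A query answers yes if $\sigma=0$. It is always right when $Ax=y$, and otherwise it errs with probability $1/p$.

\subsection{The Cell Probe Model}
The memory consists of $2^w$ cells of $w$ bits each, with fixed initial contents. We assume $w\ge 3\lg n$, so that the input fits in the address space. An operation performs a sequence of \emph{probes}, each of which reads or writes one cell. Its actions may depend in any way on its arguments and on what it has read, and its time is the number of probes. Queries may write as well. We place no further limit on space.

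A \emph{Monte Carlo} data structure uses random bits and may err. A \emph{Las Vegas} data structure uses random bits, is always correct, and is charged its expected time. The operations are chosen independently of the random bits.

\paragraph{Previous Results.}
Fredman and Saks~\cite{fs} proved lower bounds of $\Omega(\lg n/\lg\lg n)$ by their chronogram method, and P\u{a}tra\c{s}cu and Demaine~\cite{pd} reached $\Omega(\lg n)$. P\u{a}tra\c{s}cu~\cite{patrascu} obtained $\Omega((\lg n/\lg\lg n)^2)$ for two-dimensional range counting with weights of $\lg^{2+\varepsilon}n$ bits. Larsen~\cite{larsen} proved that bound for weights and cells of logarithmic size. Weinstein and Yu~\cite{wy} extended it to amortized time and to large error probability. Closest to our problem, Clifford, Gr{\o}nlund and Larsen~\cite{cgl} proved lower bounds for \emph{computing} a matrix-vector product.

Larsen asked for a super-logarithmic bound for queries with a one-bit answer. Larsen, Weinstein and Yu~\cite{lwy} gave the first, of order $\tilde\Omega(\lg^{3/2}n)$. In 2026, Ko reached $\Omega((\lg n/\lg\lg n)^2)$ for the multiphase problem with inner product~\cite{ko-ip} and with disjointness~\cite{ko-disj}. He then obtained amortized bounds that allow errors~\cite{ko-amort}, and the same bound for zero-error range parity~\cite{ko-parity}.

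None of these results separates Monte Carlo from deterministic time. Either the lower bound also holds with errors, or no faster Monte Carlo solution is known. An unconditional separation was recently found for dictionaries in linear space. Hashing achieves constant expected amortized time~\cite{dietz}, whereas deterministic solutions need $\Omega(\lg\lg n)$~\cite{dict}.

\paragraph{Our Results.}
We prove that deterministic and Las Vegas data structures for dynamic matrix-vector verification need $\Omega(w\lg n/\lg^2w)$ amortized time, whenever $\lg p=\Theta(w)$ and $w$ is at most a small power of $n$. For $w=\Theta(\lg n)$ the gap is
\[
O(1)\quad\text{versus}\quad\Omega\big((\lg n/\lg\lg n)^2\big).
\]
The problem has one-bit answers and no promise, and the Monte Carlo error is one-sided and polynomially small. For $w=n^{\varepsilon}$ the gap is $O(1)$ versus $\Omega(n^\varepsilon/\lg n)$.

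The same gaps hold for maintaining three matrices and deciding whether $AB=C$. Our problem is the case where $B$ and $C$ have one nonzero column. For the upper bound, one keeps $r^\top A$, $Bs$ and $r^\top(AB-C)s$ for two random vectors $r,s$.

We do not break the $\lg^2n$ barrier for logarithmic cell size, which remains the main open problem of the area. Nor do we claim that our bound is tight for this problem. What we show is that the highest known bound can be due entirely to the requirement of never making an error.

\paragraph{Overview.}
Section~\ref{sec:tech} reviews the techniques we build on and explains what is new. Section~\ref{sec:sim} proves a general lemma about decision trees. Section~\ref{sec:main} uses it to reduce the lower bound to a static statement, which is proved in Section~\ref{sec:static}. Section~\ref{sec:conclude} lists open problems.

\section{Techniques}
\label{sec:tech}
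The arguments below all hide the random data of a group of recent updates. Alice knows the hidden data. Bob knows the memory as it was before these updates, and he wants to run queries on the current memory. A probe is a \emph{hit} if the cell has changed and a \emph{miss} otherwise.

\paragraph{Larsen~\cite{larsen}.}
The chronogram provides $\Theta(\lg n/\lg\lg n)$ groups of geometrically growing size. For a typical group, a fast query makes few hits, apart from hits in a small set of cells that Alice can send in full. Following Panigrahy, Talwar and Wieder~\cite{ptw}, Alice also sends a sample of the changed cells. She then names many queries whose hits all lie in the sample, and their answers reveal more than she sent. Bob relies on her to choose the queries, because he cannot tell a miss from a hit outside the sample. The answers must be long enough to pay for this.

\paragraph{Ko~\cite{ko-parity}.}
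Ko lets Bob's mistakes cancel. At a sampled hit, Bob continues both with the true contents and with the old contents, and he combines the two runs with signed weights. This is done only where a change was unlikely. The likely changes are handled by a \emph{cover}, which has a short description and is rarely visited, together with a short list of the changes that the cover omits. The outcome is a one-way protocol whose output is correlated with the answer.

\paragraph{Our Technique.}
For us, the role of a query is played by a \emph{test}, which overwrites $x$ and $y$ and then asks whether $Ax=y$. This raises two difficulties.

First, a protocol that is merely correlated with the answer gives no contradiction, since Freivalds' test is such a protocol. We need the analogue of the rank bound for equality~\cite{ms}, so we need a sum of few terms that vanishes on all wrong vectors $y$ at once. We obtain it without sampling. We run a batch of tests together and use one term for each small \emph{set} of changed cells. As in~\cite{pt,patrascu}, a large batch makes such a set cost only $O(\lg w)$ bits per cell. The claim that all other probes are misses is then expanded by inclusion-exclusion. From Ko we take the idea of cancelling only unlikely changes, and the cover with its list.

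Second, a test makes polynomially many probes. Ko indexes a probe by its address and its time step, and estimates the likelihood of a change anew at each step. This loses a factor of the query time in the ratio between consecutive groups, which would leave us only $O(1)$ groups. We avoid time steps by first fixing all the hits of a run. The alleged misses then form a fixed set, which can be examined in order of address. We also construct a predictor of changed cells whose \emph{total} output is small on every input. It checks each large prediction with Alice before making it.

Finally, a Fourier argument shows that no such short sum can verify matrix-vector products.

\section{Decision Trees as Short Signed Sums}
\label{sec:sim}
A \emph{memory} is a map from addresses to contents. A \emph{tree} is a decision tree that reads cells of a memory, no cell twice, and then accepts or rejects. We write $\binom{a}{\le b}=\sum_{i\le b}\binom ai$ and recall that this is at most $(ea/b)^b$ for $1\le b\le a$.

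Throughout this section, $M_0$ is a base memory and $(M_z)_{z\in\Z}$ is a finite family of memories. The set of changed cells is $C_z=\{a: M_z(a)\ne M_0(a)\}$, and we assume $|C_z|\le W$ for all $z$. Expectations over $z$ are uniform.

\begin{lemma}
\label{lem:sim}
Let $K\le m\le W$, $T$ and $\lambda$ be positive integers with $m+2\lambda\ln|\Z|\le 2^{2w}$. For each $z$ there are a set of addresses $D_z$ and a set of bit strings $\Msg(z)$, and for each string $\mu$ and tree $\T$ there is a value $B_\mu(\T)\in\{-1,0,1\}$, such that the following hold.
\begin{enumerate}
\item $D_z\subseteq\bigcup_{z'}C_{z'}$ and $|D_z|\le 9\lambda TW$.
\item The strings in $\Msg(z)$ have length $O((Tm+W/T)w)$, and
\[
|\Msg(z)|\le\binom{W}{\le K}\binom{W}{\le m}\binom{9\lambda TW}{\le K}.
\]
\item Let $g_z(\T)=1$ if $\T$ accepts $M_z$ while reading at most $K$ cells of $C_z$ and at most $K$ cells of $D_z\setminus C_z$. Otherwise let $g_z(\T)=0$. For every tree $\T$ of depth at most $R$,
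\[
\E_z\Big|\,g_z(\T)-\sum_{\mu\in\Msg(z)}B_\mu(\T)\Big|\le\binom{R}{\le K}\binom Rm\lambda^{-m}.
\]
\end{enumerate}
\end{lemma}

The value $B_\mu(\T)$ does not depend on $z$, and the sets $D_z$ and $\Msg(z)$ do not depend on $\T$. Note also that $\lambda$ enters the number of terms with exponent $K$, but enters the error with exponent $m$. Taking $m$ to be a large multiple of $K$ will make the error far smaller than the inverse of the number of terms.

\subsection{Predicting the Changed Cells}
A \emph{pair for $z$} is a pair $(H,J)$ of subsets of $C_z$ with $|H|\le K$ and $|J|\le m$. We define a set $Q(z,H,J)$ of predicted addresses by a procedure. Its state consists of a set of candidates $\A\subseteq\Z$, which always contains $z$, and a set of addresses $Q$. An address $a\notin Q$ is \emph{likely} if $a\in C_{z'}$ for more than a $1/\lambda$ fraction of the $z'\in\A$. Let $\Lambda=\lceil 2\lambda W/m\rceil$. To \emph{settle} the state means the following.
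\begin{enumerate}
\item While there are at least $\Lambda$ likely addresses, let $L$ be the $\Lambda$ smallest of them, and ask whether $|L\cap C_z|\ge\Lambda/(2\lambda)$. Remove from $\A$ the candidates whose answer differs from that of $z$. If the answer is yes, add $L$ to $Q$.
\item When fewer than $\Lambda$ addresses are likely, add them all to $Q$.
\end{enumerate}
No address is likely in a settled state.

The procedure starts with $Q=\emptyset$ and $\A=\{z': M_{z'}\text{ agrees with }M_z\text{ on }H\}$, and it settles this state. Then, for each $a\in J$ in increasing order, it removes from $\A$ the candidates $z'$ with $a\notin C_{z'}$ and settles again. The final set $Q$ is $Q(z,H,J)$.

For an address $a$, let $J_{<a}$ be the set of elements of $J$ smaller than $a$. The run on $(H,J_{<a})$ is a prefix of the run on $(H,J)$, so $Q(z,H,J_{<a})\subseteq Q(z,H,J)$.

\begin{lemma}
\label{lem:predict}
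The procedure terminates and has the following properties.
\begin{enumerate}
\item $Q(z,H,J)\subseteq\bigcup_{z'}C_{z'}$ and $|Q(z,H,J)|\le 9\lambda W$.
\item The whole run can be reconstructed, without knowing $z$, from a \emph{record} of $O(mw)$ bits.
\item Fix a set $H$ of at most $K$ addresses, and prescribe contents for them that all differ from those in $M_0$. Let $\Z_0$ be the set of $z$ for which $M_z$ has these contents. Let $J$ be any set of $m$ addresses. Then at most $\lambda^{-m}|\Z_0|$ elements $z\in\Z_0$ satisfy
\begin{equation}
\label{eq:unpredicted}
J\subseteq C_z\quad\text{and}\quad a\notin Q(z,H,J_{<a})\text{ for all }a\in J.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Each yes adds at least $\Lambda/(2\lambda)\ge W/m$ new elements of $C_z$ to $Q$. A run therefore contains at most $m$ yes answers. When a question is asked, the average of $|L\cap C_{z'}|$ over $\A$ exceeds $\Lambda/\lambda$, and each value is at most $\Lambda$. Hence more than a $1/(2\lambda)$ fraction of $\A$ would answer yes. Each no removes all of these candidates, so a run contains at most $2\lambda\ln|\Z|$ no answers.

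The set $Q$ grows by at most $\Lambda$ at each yes, and at each of the at most $m+1$ executions of step 2. Thus $|Q|\le 3m\Lambda\le 9\lambda W$. Only likely addresses are added, and each of them is changed for some candidate. This proves the first claim.

The record lists $H$ with its contents in $M_z$, the set $J$, and the positions of the yes answers in the sequence of all answers. A position takes at most $2w$ bits, by the hypothesis of Lemma~\ref{lem:sim}. This proves the second claim.

For the third, write $J=\{a_1<\dots<a_m\}$. Let $\Z_i$ be the set of $z\in\Z_0$ that satisfy \eqref{eq:unpredicted} with $\{a_1,\dots,a_i\}$ in place of $J$. Take $z\in\Z_{i-1}$, and let $(\A,Q)$ be the final state of its run on $(H,\{a_1,\dots,a_{i-1}\})$. The set $\A$ consists exactly of those $z'\in\Z_0$ for which this run is defined and has the same answers. So the sets $\A$ that arise in this way partition $\Z_{i-1}$. If $a_i\in Q$, no member of $\A$ lies in $\Z_i$. If $a_i\notin Q$, at most a $1/\lambda$ fraction does, because the state is settled. Hence $|\Z_i|\le|\Z_{i-1}|/\lambda$.
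\end{proof}

\subsection{Proof of Lemma~\ref{lem:sim}}

\paragraph{The Cover.}
We build $D_z$ greedily from the empty set. While some pair $(H,J)$ for $z$ has more than $W/T$ elements of $C_z$ in $Q(z,H,J)\setminus D_z$, we add $Q(z,H,J)$ to $D_z$. This happens fewer than $T$ times. So $D_z$ satisfies the first claim of the lemma, and it is described by fewer than $T$ records. At the end, every pair for $z$ satisfies
\begin{equation}
\label{eq:cover}
\big|C_z\cap\big(Q(z,H,J)\setminus D_z\big)\big|\le W/T.
\end{equation}

\paragraph{The Messages.}
The set $\Msg(z)$ has one string for each triple $(H,J,I)$, where $(H,J)$ is a pair for $z$ and $I\subseteq D_z$ has size at most $K$. The string contains the records that describe $D_z$, the record of $(H,J)$, the set $I$, and the list
\[
C_z\cap\Big(I\cup\big(Q(z,H,J)\setminus D_z\big)\Big).
\]
By \eqref{eq:cover}, the list has at most $K+W/T$ addresses. The second claim follows.

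\paragraph{The Terms.}
Let $\mu$ be the string of $(H,J,I)$. Run $\T$ on the memory that equals $M_z$ on $H$ and $M_0$ elsewhere. Let $P_H$ be the set of addresses outside $H$ that this run reads. We put $B_\mu(\T)=(-1)^{|J|}$ if the following three conditions hold, and $B_\mu(\T)=0$ otherwise.
\begin{enumerate}
\item[(a)] The run reads every cell of $H$ and accepts.
\item[(b)] $I=P_H\cap D_z$.
\item[(c)] $J\subseteq P_H$, and $a\notin Q(z,H,J_{<a})$ for every $a\in P_H\cap C_z$.
\end{enumerate}
We must check that this value is determined by $\mu$ and $\T$. The string determines the run, the sets $D_z,H,J,I$, and all the sets $Q(z,H,J_{<a})$. To decide (c), it remains to know which elements of $P_H\cap Q(z,H,J)$ lie in $C_z$. When (b) holds, each of these elements lies in $I$ or in $Q(z,H,J)\setminus D_z$, so the list supplies the answer. For strings that lie in no $\Msg(z)$, we put $B_\mu=0$.

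\paragraph{Analysis.}
Fix $z$ and $\T$. Call a set $H\subseteq C_z$ \emph{realized} if $|H|\le K$, condition (a) holds, and $|P_H\cap D_z|\le K$. If $H$ is realized and $P_H\cap C_z=\emptyset$, then its run is the true run on $M_z$, and $H$ is the set of changed cells that the true run reads. Conversely, if $g_z(\T)=1$, then this set of changed cells is realized and has $P_H\cap C_z=\emptyset$. Therefore
\[
g_z(\T)=\sum_{H\text{ realized}}\mathbf 1[P_H\cap C_z=\emptyset].
\]
Since (b) determines $I$, we also have
\[
\sum_{\mu\in\Msg(z)}B_\mu(\T)=\sum_{H\text{ realized}}\;\sum_{J}(-1)^{|J|},
\]
where $J$ ranges over the subsets of $P_H\cap C_z$ of size at most $m$ that satisfy (c).

If $P_H\cap C_z$ is empty, the inner sum is $1$. Otherwise, let $a^*$ be its largest element. Adding $a^*$ to $J$ does not alter $J_{<a}$ for any $a\in P_H\cap C_z$. So if $a^*\notin J$ and $|J|<m$, then $J$ satisfies (c) exactly when $J\cup\{a^*\}$ does, and their terms cancel. The sets $J$ that remain have size $m$ and satisfy \eqref{eq:unpredicted}. Thus the error for $z$ is at most the number of pairs $(H,J)$ such that $H$ is realized, $J\subseteq P_H$, $|J|=m$, and \eqref{eq:unpredicted} holds.

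We bound the expected number of such pairs by summing over the leaves of $\T$. For a leaf $\ell$, let $H_\ell$ be the set of addresses at which the path to $\ell$ sees contents different from $M_0$, and let $P_\ell$ be the other addresses on the path. Let $\Z_\ell$ be the set of $z$ for which $M_z$ agrees with the path on $H_\ell$. A realized set $H$ leads to a leaf with $H_\ell=H$, $P_\ell=P_H$ and $z\in\Z_\ell$. Apply the third claim of Lemma~\ref{lem:predict} to each $m$-subset of $P_\ell$. The expected error is then at most
\[
\binom Rm\lambda^{-m}\sum_{\ell:\,|H_\ell|\le K}\Pr[z\in\Z_\ell].
\]
For fixed $z$, a leaf with $z\in\Z_\ell$ is determined by the set of steps at which its path departs from $M_0$. The sum is therefore at most $\binom{R}{\le K}$. This proves Lemma~\ref{lem:sim}.

\section{Dynamic Matrix-Vector Verification}
\label{sec:main}
We can now prove the lower bound.

\begin{theorem}
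\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for every constant $\alpha>0$. Let $3\lg n\le w\le n^c$, and let $p$ be a prime with $2^{\alpha w}\le p\le 2^w$. There is a distribution over sequences of $\Theta(n^2)$ operations on which every deterministic or Las Vegas data structure for dynamic matrix-vector verification over $\F_p$ makes
\[
\Omega\!\left(n^2\cdot\frac{w\lg n}{\lg^2w}\right)
\]
probes in expectation.
\end{theorem}

We take $c=10^{-4}$ and assume throughout that $n$ is sufficiently large.

\paragraph{Hard Distribution.}
Let $d$ be the largest power of two with $6d\le n$, and write $[d]=\{0,\dots,d-1\}$. We use only $d$ rows and $6d$ columns and leave all other entries zero. So we regard $A$ as a $d\times 6d$ matrix with columns indexed by $[6]\times[d]$, and we take $x\in\F_p^{6d}$ and $y\in\F_p^d$. The \emph{test} $(x,y)$ assigns all entries of the two vectors in a fixed order and then makes a query.

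The sequence has $d$ rounds, and round $\tau\in[d]$ has two parts.
\begin{enumerate}
\item For every $i\in[d]$ and $j\in[6]$, assign a uniform element of $\F_p$ to the entry of $A$ in row $i$ and column $(j,i\oplus\tau)$. Here $\oplus$ is bitwise exclusive or.
\item Draw a uniform $x$ and perform the test $(x,Ax)$.
\end{enumerate}
All draws are independent. There are $d(13d+1)$ operations, and each entry of $A$ is assigned once.

The proof uses correctness only on prefixes of such sequences followed by one arbitrary test. There are finitely many of these. We may therefore fix the random bits of a Las Vegas data structure so that it is correct on all of them and its expected cost does not increase. An operation may then depend on its position in the sequence, which does no harm below. So we consider a deterministic data structure, and we write its expected total number of probes as $d^2t$. We may assume $t\le w^2$, since otherwise the theorem holds.

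\paragraph{Popular Cells.}
Choose $\tau$ uniformly from $\{d/2,\dots,d-1\}$. The \emph{history} $h$ consists of $\tau$ and all operations before the test of round $\tau$. Given $h$, the \emph{popularity} of a cell is the probability over $x$ that the test $(x,Ax)$ probes it. Order the cells by decreasing popularity, breaking ties by address. Let $\Psi_h(s)$ be the total popularity of the first $s$ cells, or of all cells if there are fewer than $s$. The total popularity of all cells is at most the expected cost of the test. Hence for every $s$,
\begin{equation}
\label{eq:total}
\E_h\Psi_h(s)\le 2dt.
\end{equation}
Let $\beta$ be the smallest power of two that is at least $w^4$, and let $\gamma=640$.

\begin{lemma}
\label{lem:scale}
Let $k$ be a power of two with $\beta^4\le k\le d/2$, and let $N=dk$. Then
\[
\E_h\big[\Psi_h(\beta^{\gamma+4}N)-\Psi_h(N/\beta)\big]\ge\frac{d\lg p}{\gamma^2\lg\beta}.
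\]
\end{lemma}

To derive Theorem~\ref{thm:main}, apply the lemma to $k=\beta^{(\gamma+5)i}$ for all $i\ge1$ with $k\le d/2$. Since $w\le n^c$, there are $\Omega(\lg n/\lg w)$ such values. The left sides telescope, so by \eqref{eq:total} their sum is at most $2dt$. This gives $t=\Omega(w\lg n/\lg^2w)$.

\subsection{Bounding the Probes at Scale $k$}
We first state the static fact that a fast data structure would contradict. A \emph{$k$-block pattern} consists of $d/k$ submatrices of size $k\times6k$ in a $d\times6d$ matrix, no two of which share a row or a column.

\begin{lemma}
\label{lem:static}
Let $b\mid k$ and $k\mid d$, with $k\ge8$, and let $p>16$ be prime. Fix a $k$-block pattern and the entries outside it. Let $z$ be a uniform assignment to the entries in the pattern, and let $A_z$ be the resulting matrix. Let $\mathcal B$ be a family of at most $p^{dk/16}$ functions from $\F_p^{6d\times b}\times\F_p^{d\times b}$ to $[-1,1]$. Call $z$ \emph{captured} if some sum $G$ of at most $p^{db/16}$ members of $\mathcal B$, with repetitions allowed, satisfies
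\[
\E_X\Big[G(X,A_zX)-\sum_{Y\ne A_zX}|G(X,Y)|\Big]\ge\frac14,
\]
where $X$ is uniform. Then $\Pr[z\text{ is captured}]<1/4$.
\end{lemma}

The proof is in Section~\ref{sec:static}. We now prove Lemma~\ref{lem:scale}. Let $\Delta$ be its left side, and suppose that $\Delta<d\lg p/(\gamma^2\lg\beta)$.

\paragraph{Parameters.}
Set
\[
b=k/\beta^4,\quad W=\beta N,\quad R=\beta db,\quad T=\beta^2,\quad\lambda=\beta^\gamma,\quad
K=\left\lceil\frac{4db\lg p}{\gamma^2\lg\beta}\right\rceil,\quad m=\gamma K.
\]
The ratio $\lg p/\lg\beta$ tends to infinity with $n$, and $\lg p\le w$. Therefore
\begin{equation}
\label{eq:params}
db\le K\le\frac{5db\lg p}{\gamma^2\lg\beta}\qquad\text{and}\qquad K\le m\le R=N/\beta^3.
\end{equation}

\paragraph{Hiding a Window.}
The \emph{window} consists of the $k$ rounds starting at round $k(\lfloor\tau/k\rfloor-1)$. It ends before round $\tau$. Let $z$ be the matrix entries assigned in the window. Let the \emph{exterior} consist of $\tau$ and all other random draws in $h$. Given the exterior, $z$ is uniform and determines $h$. The memory at the start of the window depends only on the exterior. We write $M_z$ for the memory after $h$, and $A_z$ for the matrix at that time.

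The entries of $z$ form a $k$-block pattern. To see this, split $[d]$ into aligned intervals of length $k$. The window is one of these intervals. For a row $i$ in an aligned interval, the values $i\oplus\tau'$ with $\tau'$ in the window fill an aligned interval. This second interval depends only on the first, and different intervals of rows give different ones.

Call $h$ \emph{light} if at most $W$ cells are written from the start of the window to the end of $h$. This period lies within the $2k$ rounds ending with round $\tau$, so a given round belongs to it for at most $2k$ of the $d/2$ values of $\tau$. The expected number of writes in the period is thus at most $4kdt=4Nt$. Hence $h$ is light except with probability $4t/\beta=o(1)$.

\paragraph{Publishing the Popular Cells.}
For each exterior, partition the values of $z$ with a light history according to the addresses and contents of the $N/\beta$ most popular cells of $M_z$. Call these cells \emph{published}. For each part, let $M_0$ be the memory at the start of the window, with the published cells overwritten by their published contents. Within the part, each set $C_z$ has size at most $W$ and contains no published cell.

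Apply Lemma~\ref{lem:sim} to each part. Its hypothesis holds because $\lambda\le n$ and $\ln|\Z|\le 6Nw$, so that $m+2\lambda\ln|\Z|\le n^6\le2^{2w}$. We prefix every message with the published cells and their contents, so that a message identifies its part.

By the first claim of that lemma, $D_z$ contains no published cell either. Moreover $|C_z\cup D_z|\le10\beta^{\gamma+3}N\le\beta^{\gamma+4}N-N/\beta$. The total popularity of $C_z\cup D_z$ is therefore at most
\begin{equation}
\label{eq:mass}
\Psi_h(\beta^{\gamma+4}N)-\Psi_h(N/\beta).
\end{equation}

\paragraph{A Batch of Tests.}
For $X\in\F_p^{6d\times b}$ and $Y\in\F_p^{d\times b}$, we define a tree $\T_{X,Y}$. It simulates the $b$ tests given by corresponding columns of $X$ and $Y$. Each is run as the test of round $\tau$, starting from the same input memory. The tree reads a cell the first time any of the tests probes it, and it keeps the writes of each test private to that test. It accepts if all $b$ queries answer yes. It rejects in all other cases, and it stops and rejects if it would have to read more than $R$ cells.

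Write $g_z(X,Y)=g_z(\T_{X,Y})$ and
\[
G_z(X,Y)=\sum_{\mu\in\Msg(z)}B_\mu(\T_{X,Y}).
\]
If the history is not light, put $g_z=G_z=0$. Since the data structure never errs,
\begin{equation}
\label{eq:sound}
g_z(X,Y)=0\quad\text{whenever }Y\ne A_zX.
\end{equation}

Now draw $h$ and a uniform $X$, and let $Y=A_zX$. All $b$ queries answer yes. By \eqref{eq:total}, the tests probe more than $R$ cells with probability at most $2dtb/R=o(1)$. By \eqref{eq:mass}, the probability that $h$ is light and the tests probe more than $K$ cells of $C_z\cup D_z$ is at most $b\Delta/K\le1/4$. So $g_z(X,A_zX)=1$ with probability at least $3/4-o(1)$. We fix an exterior for which
\begin{equation}
\label{eq:complete}
\E_{z,X}\,g_z(X,A_zX)\ge2/3.
\end{equation}

\paragraph{Analysis.}
We bound the number of messages, the number of terms, and the error.

By \eqref{eq:params}, both $Tm$ and $W/T$ are at most $N/\beta$. Including its prefix, a message thus has $O(Nw/\beta)=o(N\lg p)$ bits. So the family $\mathcal B$ of all functions $(X,Y)\mapsto B_\mu(\T_{X,Y})$ has at most $p^{dk/16}$ members.

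Next, $W/m\le W/K\le\beta^5$ and $9\lambda TW/K\le9\beta^{\gamma+7}$. The number of terms in $G_z$ is therefore at most
\[
\beta^{6K}\cdot\beta^{6m}\cdot\beta^{(\gamma+8)K}\le\beta^{8\gamma K}\le p^{40db/\gamma}=p^{db/16}.
\]

Finally, $R/m\le R/K\le\beta$. Averaging the third claim of Lemma~\ref{lem:sim} over the parts gives, for every $X$ and $Y$,
\[
\E_z|g_z(X,Y)-G_z(X,Y)|\le\beta^{2K}\beta^{2m}\beta^{-\gamma m}\le\beta^{-\gamma^2K/2}\le p^{-2db}.
\]
Put $\mathrm{err}(z)=\E_X\sum_Y|g_z(X,Y)-G_z(X,Y)|$. There are $p^{db}$ matrices $Y$, so $\E_z\,\mathrm{err}(z)\le p^{-db}$. Hence $\mathrm{err}(z)\le1/4$ for all but an $o(1)$ fraction of the $z$. By \eqref{eq:complete}, at least a third of the $z$ have $\E_X\,g_z(X,A_zX)\ge1/2$. If $z$ has both properties, then \eqref{eq:sound} gives
\[
\E_X\Big[G_z(X,A_zX)-\sum_{Y\ne A_zX}|G_z(X,Y)|\Big]\ge\E_X\,g_z(X,A_zX)-\mathrm{err}(z)\ge\frac14.
\]
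So at least a $1/3-o(1)$ fraction of the $z$ are captured. This contradicts Lemma~\ref{lem:static} and proves Lemma~\ref{lem:scale}.

\section{The Static Bound}
\label{sec:static}
It remains to prove Lemma~\ref{lem:static}. The idea is that an exact verifier must have information about \emph{every} fingerprint $A_z^\top U$, while a single member of $\mathcal B$ has information about very few of them. Write $\Gamma=p^{db/16}$ and $v=k/b$.

\paragraph{Lists of Fingerprints.}
Let $\omega=e^{2\pi\mathrm{i}/p}$, and let $\langle\cdot,\cdot\rangle$ be the entrywise inner product of matrices over $\F_p$. For a function $B$, and for $U\in\F_p^{d\times b}$ and $V\in\F_p^{6d\times b}$, define
\[
c_B(U,V)=\E_X\sum_YB(X,Y)\,\omega^{\langle U,Y\rangle-\langle V,X\rangle}.
\]
For $B\in\mathcal B$, Parseval's identity in the variable $X$ gives $\sum_V|c_B(U,V)|^2\le p^{2db}$. So the list
\[
L_B(U)=\{V:|c_B(U,V)|\ge1/(4\Gamma)\}
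\]
has at most $16\Gamma^2p^{2db}$ elements. The lists do not depend on $z$. Let
\[
f_B(z)=\Pr_U[A_z^\top U\in L_B(U)],
\]
where $U$ is uniform.

Suppose that $z$ is captured by $G$. We have $\langle A_z^\top U,X\rangle=\langle U,A_zX\rangle$, so for every $U$,
\[
\mathrm{Re}\,c_G(U,A_z^\top U)=\mathrm{Re}\,\E_X\sum_YG(X,Y)\,\omega^{\langle U,Y-A_zX\rangle}\ge\frac14.
\]
By linearity, for every $U$, one of the at most $\Gamma$ summands $B$ of $G$ has $A_z^\top U\in L_B(U)$. Some summand therefore has $f_B(z)\ge1/\Gamma$. Markov's inequality and a union bound give
\begin{equation}
\label{eq:moment}
\Pr[z\text{ is captured}]\le\Gamma^v\sum_{B\in\mathcal B}\E_z\big[f_B(z)^v\big].
\end{equation}

\paragraph{The Moment.}
The expectation in \eqref{eq:moment} is the probability that $A_z^\top U_j\in L_B(U_j)$ for all $j$, where $z,U_1,\dots,U_v$ are independent and uniform. Place the $U_j$ side by side to form a uniform $d\times k$ matrix $\bar U$. The rows of block $i$ of the pattern select a $k\times k$ submatrix $\bar U_i$ of $\bar U$. Let $r_i$ be its rank, and let $r=\sum_ir_i$.

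First fix $\bar U$ with $r\ge d/2$. Each of the $6k$ columns of block $i$ contributes one row to $A_z^\top\bar U$. This row is uniform on a coset of the row space of $\bar U_i$, and all the rows are independent. So $A_z^\top\bar U$ is uniform on a set of $p^{6kr}\ge p^{3dk}$ matrices. The probability that it matches all $v$ lists is at most
\[
(16\Gamma^2p^{2db})^v\,p^{-3dk}=16^v\,p^{-7dk/8}\le p^{-3dk/4},
\]
where we used $16^v\le p^k\le p^{dk/8}$.

Next we bound the probability that $r<d/2$. In that event we can choose, in each $\bar U_i$, a set of $s_i$ columns that spans its column space, with $\sum_is_i<d/2$. There are at most $2^d$ choices of such sets. For a fixed choice, each remaining column of $\bar U_i$ falls in the span of the chosen ones with probability at most $p^{s_i-k}$. These events are independent once the chosen columns are fixed. By the Cauchy--Schwarz inequality,
\[
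\sum_i(k-s_i)^2\ge\frac{(d/2)^2}{d/k}=\frac{dk}4.
\]
Hence $\Pr[r<d/2]\le2^dp^{-dk/4}$.

The two cases together give $\E_z[f_B(z)^v]\le2^{d+1}p^{-dk/4}$. We have $\Gamma^v=p^{dk/16}$ and $|\mathcal B|\le p^{dk/16}$, so \eqref{eq:moment} yields
\[
\Pr[z\text{ is captured}]\le2^{d+1}p^{-dk/8}\le2^{d+1}16^{-d}<\frac14.
\]
This proves Lemma~\ref{lem:static}, and with it Theorem~\ref{thm:main}.

\section{Concluding Remarks}
\label{sec:conclude}
We have shown that a problem with constant Monte Carlo complexity can require $\Omega((\lg n/\lg\lg n)^2)$ time per operation when errors are forbidden.

Maintaining $Ax-y$ explicitly solves the problem deterministically in $O(n)$ time, and we expect the true complexity to be polynomial even for $w=\Theta(\lg n)$. Our method cannot show this. A test is described by $O(w)$ bits per operation, so a sum with one term for each possible batch always exists, and there are only $O(\lg n)$ scales. The method therefore stops at $O(w\lg n)$.

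Two other questions seem closer. Our bound treats Las Vegas and deterministic data structures alike, and it would be interesting to separate these two by a super-logarithmic factor. Our proof also uses that a test has only one accepting run, since we add up runs and need the total to be $0$ or $1$. We do not know whether Theorem~\ref{thm:main} holds for nondeterministic data structures.

\end{document}
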